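# Every harmonic torus is of finite type up to unitons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every harmonic map from a 2-torus to U(n), or to a complex Grassmannian, is obtained from a harmonic torus of finite type by adding at most n−1 unitons. The bound is sharp. We prove a corresponding theorem, after a finite covering of the torus, for every symmetric or k-symmetric space of compact type. We also show that a harmonic torus f is itself of finite type exactly when f\*TN⊗ℂ is semistable. No condition is imposed on the derivative of the map or on the rank of the target.

## 1. Introduction

### Previous results

Uhlenbeck [Uh] proved that every harmonic map $S^2\to U(n)$ is obtained from a constant by adding at most $n-1$ unitons. Other compact groups and symmetric spaces were treated in [BR, BG].

For a torus $T=\mathbb C/\Gamma$, the basic solutions are the maps of *finite type*, which come from commuting Lax flows on finite-dimensional spaces. The following was known.

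* Hitchin [Hi] classified harmonic tori in $SU(2)$ and showed that their spectral curves have finite genus. Pinkall and Sterling [PiS] treated non-conformal tori in $S^2$.
* Burstall, Ferus, Pedit and Pinkall [BFPP] (see also [BP1]) proved that a harmonic torus is of finite type if $\partial f/\partial z$ lies in a single *semisimple* orbit. Burstall and Pedit [BP2] showed that such maps are dressing transforms of vacuum solutions. Their appendix shows that nilpotent derivatives behave quite differently.
* Harmonic tori were classified in $S^n$ and $\mathbb CP^n$ by Burstall [Bu] (see also [Mc]). Udagawa [Ud] treated some low-dimensional Grassmannians and quaternionic projective spaces.
* Adding a uniton can destroy finite type [CP]. There are tori in $\mathbb HP^n$ that have neither finite type nor finite uniton number [Pa]. A criterion for finite uniton number is given in [APW].

The classification problem is surveyed in [UO]. To my knowledge, no structure theorem for all harmonic tori in general compact symmetric spaces, or in $U(n)$, was known.

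### New results

Let $N=G/K$ be a $k$-symmetric space, with $G$ compact semisimple and defining automorphism $\tau$. Put $\omega=e^{2\pi i/k}$. We consider *primitive harmonic* maps in the sense of [BP2]. For $k=2$ these are all harmonic maps into symmetric spaces of compact type.

**Theorem A.** *A primitive harmonic map $f:T\to N$ is of finite type if and only if $f^*TN\otimes\mathbb C$ is semistable. The holomorphic structure is the one induced by the canonical connection, which is the Levi-Civita connection when $k=2$.*

**Theorem B.** *Every harmonic map $\varphi:T\to U(n)$ can be written as*
$$\varphi=\varphi_0\,(\pi_1-\pi_1^\perp)\cdots(\pi_{n-1}-\pi_{n-1}^\perp),$$
*where $\varphi_0:T\to U(n)$ is harmonic of finite type and each $\pi_j$ is a uniton, possibly trivial, for the preceding partial product. If $\varphi$ maps into a Grassmannian (that is, $\varphi^2=1$), then $\varphi_0$ and all partial products can be chosen to map into Grassmannians. The number $n-1$ cannot be lowered.*

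For general $N$, the map $gK\mapsto \mathrm{Ad}\,g\circ\tau\circ\mathrm{Ad}\,g^{-1}$ is a finite covering of a conjugacy class in $\mathrm{Aut}(\mathfrak g)$. We use it to regard $f$ as a map into $\mathrm{Aut}(\mathfrak g)$, and we take $G$ to be the adjoint group.

**Theorem C.** *Let $f:T\to N$ be primitive harmonic, with associated family of flat connections $\nabla$. On a finite covering torus $T'$ there are*

* *a primitive harmonic map $f_0:T'\to N_0$ of finite type, with family $\nabla^0$, and*
* *a smooth map $u$ from $T'$ to the based loops in $G$ that are Laurent polynomials in $\lambda$,*

*such that*
$$\nabla=u^{-1}\nabla^0u,\qquad f=f_0\cdot u|_{\lambda=1/\omega}.$$
*The degree of $u$ is bounded in terms of $\mathfrak g$ alone. The space $N_0$ is defined by an automorphism $\tau_0$ with $\tau_0^k=1$, in the same component of $\mathrm{Aut}(\mathfrak g)$ as $\tau$.*

The change from $N$ to $N_0$ already occurs in Uhlenbeck's factorisation, where a uniton can change the Grassmannian.

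All three theorems rest on a normal form that needs no reality condition.

**Theorem D.** *Let $\nabla^\lambda=d+A\,dz+A'\,d\bar z$ be flat connections on $T\times\mathbb C^n$, with $A'$ and $\lambda^mA$ holomorphic in $\lambda$ near $0$, where $m\ge1$. Then a gauge transformation on $T$, meromorphic at $\lambda=0$, takes $\nabla$ to*
$$d+C(\lambda)\,dz+B(\lambda)\,d\bar z,$$
*where $B$ and $\lambda^mC$ commute, are independent of $z$, and are holomorphic at $0$.*

*Suppose also that $\nabla^\lambda$ is holomorphic on $\mathbb C^*$ and satisfies the same hypothesis at $\infty$ with $z$ and $\bar z$ exchanged. Then its holonomy spectral curve has finite genus.*

In particular, every harmonic torus in a compact group or symmetric space has a spectral curve of finite genus. Theorem D also applies, with $m=2$, to the associated family [BQ] of a constrained Willmore torus in a sphere of any dimension. Finite genus for these was proved in $S^4$ by Bohle [Bo].

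Section 8 expresses every harmonic torus through a Laurent polynomial and elliptic functions. We do not solve the transcendental period conditions that decide which finite type maps of the plane close up. We also do not know whether the covering in Theorem C is needed.

The proofs adapt Langton's semistable reduction [La] and a lemma of Gérard and Levelt [GL]. Destabilising subbundles were used as unitons on $S^2$ in [Va, BR]. The use of the holomorphic bundle at $\lambda=0$ goes back to [Hi] in rank two.

## 2. Preliminaries

Write $\partial=\partial/\partial z$ and $\bar\partial=\partial/\partial\bar z$.

### 2.1 Families

We use smooth functions on $T\times\{0<|\lambda|<\varepsilon\}$ that are holomorphic in $\lambda$, and we shrink $\varepsilon$ freely. Such a function is *regular* if it extends smoothly over $\lambda=0$. It is *meromorphic* if a power of $\lambda$ times it is regular. For gauge transformations we require the same of the inverse.

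A *family of order $m\geq1$* is a flat connection $\nabla=d+A\,dz+A'd\bar z$ on $T\times \mathbb C^n$ with $A'$ and $\lambda^mA$ regular. Its *central bundle* is the degree zero holomorphic bundle
$$E(\nabla)=(T\times\mathbb C^n,\ \bar\partial+A'|_{\lambda=0}).$$
By flatness, the *Higgs field* $\Phi=(\lambda^mA)|_{\lambda=0}$ is a holomorphic endomorphism of $E(\nabla)$.

### 2.2 Harmonic families

Let $G\subset U(n)$ be compact and connected, and write $\bar X=-X^*$. A *harmonic family* is a family of flat connections
$$\nabla^\lambda=d+\alpha_\lambda,\qquad \alpha_\lambda=(\lambda^{-1}-1)\Phi\,dz+(\lambda-1)\bar\Phi\,d\bar z,\qquad \Phi:T\to\mathfrak g^{\mathbb C}.\tag{1}$$
A map $\varphi:T\to G$ is harmonic exactly when (1) is flat for $\Phi=-\frac12\varphi^{-1}\partial\varphi$ [Uh]. For $G=U(n)$, a *uniton* is the orthogonal projection $\pi$ onto a $\Phi$-invariant holomorphic subbundle of $E(\nabla)$. Adding it means gauging $\nabla$ by $\pi+\lambda\pi^\perp$.

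Now let $f:T\to N$ be primitive harmonic. A local frame $\tilde f$ has $\tilde f^{-1}d\tilde f=\alpha'_{-1}+\alpha_0+\alpha''_1$, and the connections
$$d+\lambda^{-1}\alpha'_{-1}+\alpha_0+\lambda\alpha''_1\tag{2}$$
are flat [BP2, §1]. Gauging by $\tilde f^{-1}$ gives (1), with $\Phi\,dz=\mathrm{Ad}\tilde f\,\alpha'_{-1}$. On $T\times\mathfrak g^{\mathbb C}$ we have $f\nabla^\lambda f^{-1}=\nabla^{\omega\lambda}$. Equivalently, $\nabla$ commutes with
$$(\theta s)(z,\lambda)=f(z)^{-1}s(z,\omega\lambda).\tag{3}$$

Conversely, suppose $f:T\to\mathrm{Aut}(\mathfrak g)$ has $f^k=1$ and (3) commutes with a harmonic family. Comparing coefficients shows that $f\Phi=\omega^{-1}\Phi$ and that $f$ is parallel for
$$D=d-\Phi\,dz-\bar\Phi\,d\bar z.$$
So $f$ lies in one conjugacy class, and in a local frame the family has the form (2). Hence $f$ is primitive harmonic with family $\nabla$.

A harmonic family is of *finite type* if it has a *polynomial Killing field*. This is a map $\xi=\sum_{|j|\le d}\lambda^j\xi_j(z)$, with $z\in\mathbb C$ and $d\geq 1$, that is $\mathfrak g$-valued for $|\lambda|=1$ and satisfies
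$$d\xi+[\alpha_\lambda,\xi]=0,\qquad \xi_{-d}=\Phi.$$

This is the usual notion. The Lax equations of [BFPP, BP2] provide such a $\xi$. Conversely, multiplying $\xi$ by a scalar Laurent polynomial that is real on $S^1$, we can arrange either $\xi|_{\lambda=1}=0$, as in [BFPP], or $d\equiv1 \bmod k$. In the latter case, averaging over $\theta$ makes $\xi$ equivariant. Formula (9) below then shows that the extended framing is given by Symes' formula, which characterises finite type in [BP2, §2.4].

### 2.3 Lattices

Let $\mathcal O=\mathbb C\{\lambda\}$ and $\mathcal K=\mathcal O[\lambda^{-1}]$. A *lattice* is an $\mathcal O$-module $L$ with $\lambda^\ell\mathcal O^n\subset L\subset\lambda^{-\ell}\mathcal O^n$ for some $\ell$. Formal power series give the same set of lattices.

A *lattice bundle* is a family of lattices $L(z)$, $z\in T$, forming a smooth subbundle of $T\times\lambda^{-\ell}\mathcal O^n/\lambda^\ell\mathcal O^n$. It is *admissible* for a family of order $m$ if $\nabla_{\bar z}$ and $\lambda^m\nabla_z$ preserve its sections. Then $\nabla_{\bar z}$ makes $L/\lambda L$ a holomorphic bundle.

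Let $\Omega G$ be the group of Laurent polynomial loops $v$ with $v(S^1)\subset G$ and $v(1)=1$. We use the Grassmannian model [PrS, Ch. 8], [Se] in the following form.

* Every lattice is $v\mathcal O^n$ for a unique $v\in\Omega U(n)$, and $v$ is smooth in $z$ for a lattice bundle.
* If the lattice lies in $G^{\mathbb C}(\mathcal K)\cdot\mathcal O^n$, then $v\in\Omega G$.

By uniqueness, a unitary Laurent polynomial loop that maps $\mathcal O^n$ onto itself is independent of $\lambda$.

**Lemma 2.1.** *If $L=v\mathcal O^n$, with $v:T\to\Omega G$, is admissible for a harmonic family $\nabla$, then $v^{-1}\nabla v$ is a harmonic family with central bundle $L/\lambda L$.*

*Proof.* The new connection form is a Laurent polynomial, is $\mathfrak g$-valued on $S^1$, and vanishes at $\lambda=1$. At $\lambda=0$ its $(0,1)$-part is regular and its $(1,0)$-part has at most a simple pole. These properties force the form (1). ∎

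## 3. The normal form

Let $\Gamma^\vee$ be the lattice of those $b\in\mathbb C$ for which $e_b(z)=e^{b\bar z-\bar bz}$ is $\Gamma$-periodic. The $e_b$ form the Fourier basis on $T$, and $\bar\partial e_b=be_b$. Fourier expansion gives:

**(F)** *If $P(\lambda)$ is a matrix holomorphic at $0$, and $P(0)$ has no eigenvalue in $\Gamma^\vee\setminus\{0\}$, then for small $\lambda$ every solution of $\bar\partial s+P(\lambda)s=0$ on $T$ is independent of $z$.*

Call a matrix *non-resonant* if no difference of its eigenvalues lies in $\Gamma^\vee\setminus\{0\}$. Call it *strongly non-resonant* if the group generated by its eigenvalues meets $\Gamma^\vee$ only in $0$.

For a holomorphic bundle $E$ of degree zero, let $E^+$ be the part of its Harder–Narasimhan filtration with positive slopes. Then:

* $E$ is semistable exactly when $E^+=0$, and otherwise $\deg E^+>0$;
* every subsheaf of $E/E^+$ has degree at most $0$;
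* every proper subsheaf of $E^+$ has degree less than $\deg E^+$;
* $\mathrm{Hom}(E^+,E/E^+)=0$.

**Lemma 3.1.** *For a bundle $E$ of degree zero on $T$, the following are equivalent.*

1. *$E$ is semistable.*
2. *$E\cong(T\times\mathbb C^n,\bar\partial+B_0)$ with $B_0$ constant.*
3. *The holomorphic structure of $E$ is the $(0,1)$-part of a flat connection.*

*In (2), $B_0$ can be taken non-resonant. After a finite covering of $T$, it can be taken strongly non-resonant.*

*Proof.* (1)⇒(2). The indecomposable summands of $E$ have degree zero. By Atiyah [At], an indecomposable bundle of degree zero and given rank is unique up to tensoring with a degree zero line bundle. These line bundles are given by the operators $\bar\partial+b$, $b\in\mathbb C$. If $J$ is a Jordan block, then $\bar\partial+J$ is indecomposable, because by (F) its endomorphisms are the polynomials in $J$. This gives (2).

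(2)⇒(3). Use $d+B_0\,d\bar z$.

(3)⇒(1). The operator $\nabla_z$ induces a holomorphic map $E^+\to E/E^+$, which must vanish. So $E^+$ is flat, has degree zero, and is therefore zero.

Multiplying a generalised eigenspace of $B_0$ by $e_b$ shifts its eigenvalue by $b$. So we can use one representative for each class modulo $\Gamma^\vee$, and this gives non-resonance.

Finally, let $\Delta\subset\mathbb C/\Gamma^\vee$ be the group generated by the eigenvalues, and let $\ell$ be the order of its torsion subgroup. The torus $\mathbb C/\ell\Gamma$ has dual lattice $\ell^{-1}\Gamma^\vee$, and the image of $\Delta$ in $\mathbb C/\ell^{-1}\Gamma^\vee$ is free abelian. Lift this image to $\mathbb C$ by a homomorphism, and use the lifts as eigenvalues. ∎

**Lemma 3.2.** *Let $\nabla$ be a family of order $m$ with $E(\nabla)\cong(T\times\mathbb C^n,\bar\partial+B_0)$, where $B_0$ is non-resonant. Then there is a regular gauge transformation $h$ with*
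$$h^{-1}\nabla h=d+C(\lambda)\,dz+B(\lambda)\,d\bar z,\qquad B(0)=B_0,\quad [B,C]=0.\tag{4}$$

*Proof.* We may assume $A'|_{\lambda=0}=B_0$. Let $H^s$ be the Sobolev space of matrix functions on $T$, and $H^s_0$ the subspace of mean zero. Near $(0,B_0)$, consider the holomorphic map
$$H^3_0\times\mathfrak{gl}_n\to H^2,\qquad (X,B)\mapsto\big((1+X)B-\bar\partial X\big)(1+X)^{-1}.$$
Its derivative there is $(X,B')\mapsto B'-\bar\partial X-[B_0,X]$. By Fourier expansion and non-resonance, this is an isomorphism.

The inverse function theorem gives $h=1+X$ and $B$, holomorphic in $\lambda$, with $\bar\partial h+A'h=hB$. Bootstrapping this equation shows that $h$ is holomorphic with values in every $H^s$. So $h$ is regular.

In the new gauge, flatness reads $\bar\partial C+[B,C]=0$. By (F), $C$ is independent of $z$, and so $[B,C]=0$. ∎

**Lemma 3.3.** *Every family of order $m$ is meromorphically gauge equivalent to a family of order $m$ with semistable central bundle.*

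*Proof.* Put $L_0=\mathcal O^n$. Given an admissible $L_j$, put $E_j=L_j/\lambda L_j$ and $F_j=E_j^+$. Let $L_{j+1}\subset L_j$ be the preimage of $F_j$.

The Higgs field preserves $F_j$, because $\mathrm{Hom}(F_j,E_j/F_j)=0$. Hence $L_{j+1}$ is admissible. In a gauge where $L_j=\mathcal O^n$, we have $L_{j+1}=\Lambda\mathcal O^n$, where $\Lambda$ is $1$ on $F_j$ and $\lambda$ on any smooth complement. So each $E_j$ is the central bundle of a family of order $m$ that is meromorphically gauge equivalent to $\nabla$. We must show that some $F_j$ is zero.

There is a holomorphic exact sequence
$$0\to E_j/F_j\xrightarrow{\ \lambda\ }E_{j+1}\to F_j\to0.$$
The kernel of $F_{j+1}\to F_j$ has degree at most $0$. Hence $\deg F_{j+1}\le\deg F_j$, with equality only if this map is onto.

Suppose that no $F_j$ is zero. The degrees are then eventually constant. From that point the ranks are non-decreasing, so they too are eventually constant. After renumbering and changing gauge, we may assume that $F_{j+1}\to F_j$ is an isomorphism for every $j\ge0$.

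Fix a smooth splitting $T\times\mathbb C^n=F\oplus V$ with $F=F_0$, and put $\Lambda=1_F\oplus\lambda1_V$. In the frame $\Lambda$ of $L_1$, the subbundle $E_0/F_0\subset E_1$ is $V$. So $F_1$ is the graph of a smooth map $p_1:F\to V$, and $L_2=\Lambda(1+p_1)\Lambda\mathcal O^n$. In this frame, $E_1/F_1\subset E_2$ is again $V$. Repeating, and using $\Lambda p_j\Lambda^{-1}=\lambda p_j$, we obtain
$$L_{m+1}=(1+\lambda p_1+\dots+\lambda^mp_m)\,\Lambda^{m+1}\mathcal O^n.$$

Apply the regular gauge transformation $1+\sum\lambda^jp_j$. Now both $\mathcal O^n$ and $\Lambda^{m+1}\mathcal O^n$ are admissible. The off-diagonal blocks of the connection therefore have the following orders.

| | $F\to V$ | $V\to F$ |
|---|---|---|
| $\nabla_z$ | $O(\lambda)$ | $O(\lambda^{-m})$ |
| $\nabla_{\bar z}$ | $O(\lambda^{m+1})$ | $O(1)$ |

Since $\nabla$ is flat, the curvature of the induced connection on $F$ is, up to sign, the wedge product of the two off-diagonal blocks. It is therefore $O(\lambda)$, uniformly on $T$. The Chern–Weil formula, with $\lambda\to0$, gives $\deg F=0$. This contradicts $F\ne0$. ∎

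**Proof of Theorem D.** The normal form follows from Lemmas 3.3, 3.1 and 3.2.

The spectral curve $\Sigma$ is the normalisation of the curve of joint eigenvalues of the holonomies along two generators of $\Gamma$. It is a finite branched covering of $\mathbb C^*$, possibly disconnected.

Near $\lambda=0$, the holonomies are simultaneously conjugate to $\exp(-\gamma C-\bar\gamma B)$, $\gamma\in\Gamma$. The joint eigenvalues of $(C,B)$ are meromorphic functions of $t=\lambda^{1/r}$ for some $r$. So, over a small punctured disc, $\Sigma$ is covered by finitely many punctured $t$-discs. Since $t\mapsto t^r$ is unbranched there, so is $\Sigma\to\mathbb C^*$. The same holds near $\infty$. Hence there are finitely many branch points, and $\Sigma$ is compactified by adding finitely many points. ∎

## 4. Finite type and semistability

**Proposition 4.1.** *A harmonic family $\nabla$ on $T$, for $G\subset U(n)$, is of finite type if and only if $E(\nabla)$ is semistable.*

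*Proof.* Suppose $\nabla$ has a polynomial Killing field of degree $d$. All such fields form a finite-dimensional real affine space, on which $\Gamma$ acts by translation in $z$. Since $\nabla^\lambda$ is unitary for $|\lambda|=1$, the integral $\int_{S^1}|\xi(z,\lambda)|^2$ is independent of $z$. The unique field $\xi$ minimising it is therefore $\Gamma$-periodic.

The connection $\nabla-\lambda^{d-1}\xi\,dz$ on $T$ is flat, because $\xi$ is parallel. It is regular at $0$, because $\xi_{-d}=\Phi$. Its value at $\lambda=0$ is a flat connection inducing the holomorphic structure of $E(\nabla)$. By Lemma 3.1, $E(\nabla)$ is semistable.

Conversely, suppose $E(\nabla)$ is semistable. Take a regular $h$ as in (4), with $B(0)$ non-resonant. After conjugating $B$ and $C$, we may assume $h|_{z=0}=1$. Let $Z_\lambda\subset\mathfrak{gl}_n$ be the space of values at $z=0$ of $\nabla^\lambda$-parallel endomorphisms on $T$. It has three descriptions.

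* On $\mathbb C^*$, it is the commutant of the holonomy.
* For small $\lambda\neq0$, it is the commutant of $B(\lambda)$ and $\lambda C(\lambda)$, by (F).
* By reality, $Z_{1/\bar\lambda}=\overline{Z_\lambda}$.

So near every point of $\mathbb P^1$ it is the kernel of a holomorphic matrix. Hence it agrees, outside a finite set, with a holomorphic subbundle $\mathcal Z\subset\mathbb P^1\times\mathfrak{gl}_n$.

The local section $\lambda C$ of $\mathcal Z$ has the value $\Phi(0)$ at $\lambda=0$. For large $\ell$, the bundle $\mathcal Z(\ell\cdot\infty)$ is globally generated. So $\mathcal Z$ has a polynomial section $\zeta(\lambda)$, of degree at most $\ell$, with $\zeta(0)=\Phi(0)$. Extend it to a parallel endomorphism $\zeta(z,\lambda)$, holomorphic in $\lambda\in\mathbb C^*$.

Near $\lambda=0$ this extension equals $h\,\zeta(\lambda)\,h^{-1}$. It is therefore regular, with $\zeta(z,0)=\Phi(z)$. The same regularity holds for the section $\lambda^\ell\,\overline{\zeta(1/\bar\lambda)}$. Hence $\zeta(z,\cdot)$ is a polynomial of degree at most $\ell$ for every $z$.

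Orthogonal projection $\mathfrak{gl}_n\to\mathfrak g^{\mathbb C}$ is $G^{\mathbb C}$-equivariant, so we may assume that $\zeta$ is $\mathfrak g^{\mathbb C}$-valued. For $d>\ell$,
$$\xi=\lambda^{-d}\zeta(z,\lambda)+\lambda^d\,\overline{\zeta(z,1/\bar\lambda)}$$
is a polynomial Killing field. ∎

**Proof of Theorem A.** Use the adjoint representation. The reductive splitting $\mathfrak g=\mathfrak k\oplus\mathfrak m$ gives a $D$-parallel splitting
$$E(\nabla)=E_{\mathfrak k}\oplus E_{\mathfrak m},\qquad E_{\mathfrak m}=f^*TN\otimes\mathbb C.$$
Here $D$ restricts to the canonical connection on $E_{\mathfrak m}$. Both summands are complexifications of real bundles, so both have degree zero. If $E(\nabla)$ is semistable, then so is $E_{\mathfrak m}$.

Conversely, let $E_{\mathfrak m}$ be semistable. By Lemma 3.1, so is $E_{\mathfrak m}\otimes E_{\mathfrak m}$. The $\mathfrak k$-component of the bracket is a map $E_{\mathfrak m}\otimes E_{\mathfrak m}\to E_{\mathfrak k}$ that is parallel for the unitary connection $D$. Its image is isomorphic to a direct summand of $E_{\mathfrak m}\otimes E_{\mathfrak m}$, and so is semistable of degree zero.

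The orthogonal complement of this image in $E_{\mathfrak k}$ is parallel and centralises $E_{\mathfrak m}$. On it $D=d$, so it is flat. Thus $E(\nabla)$ is semistable. Proposition 4.1 completes the proof. ∎

## 5. A uniform bound

Lemma 3.3 gives no uniform bound on the number of modifications. The next result supplies one.

**Proposition 5.1.** *Let $L$ be an admissible lattice bundle for a constant family $d+C\,dz+B\,d\bar z$ of order $1$, with $B(0)$ non-resonant. Then the lattice $L^*=\sum_{z\in T}L(z)$ is preserved by $B$ and $\lambda C$, and*
$$\lambda^{n-1}L^*\subset L(z)\subset L^*\qquad\text{for all }z\in T.\tag{5}$$

We will twice use the following fact from linear algebra.

**(S)** *Suppose a $\mathbb C$-linear operator $\delta$ preserves a finite direct sum $\bigoplus_\mu U_\mu$, with $\delta-\mu$ nilpotent on $U_\mu$ for distinct numbers $\mu$. Then the projections onto the $U_\mu$ are polynomials in $\delta$, so they preserve every $\delta$-stable subspace.*

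Let $\mathcal M$ be the field of meromorphic functions of $z\in\mathbb C$.

**Lemma 5.2.** *Let $Q$ be a diagonal $n\times n$ matrix whose entries are polynomials in $t^{-1}$ over $\mathbb C$, of degree at most $r$ and without constant term. Let $W\subset\mathcal M((t))^n$ be an $\mathcal M[[t]]$-lattice preserved by $t^r(\partial+Q)$. Then there is a $\partial$-stable lattice $W'$ with*
$$W\subset W'\subset t^{-r(n-1)}W.$$

*Proof.* We use induction on $r$. If $r=0$, then $Q=0$ and we take $W'=W$.

Let $r\ge1$. Group the coordinates according to the value $\mu$ of the corresponding entry of $t^rQ$ at $t=0$. Apply (S) to $t^r(\partial+Q)$ acting on $t^{-\ell}\mathcal M[[t]]^n/t^\ell\mathcal M[[t]]^n$, for $\ell$ large. It shows that $W$ splits according to these groups. Treating the summands separately, we may assume there is a single $\mu$. Subtracting $\mu t^{-r}$ from $Q$ does not affect the hypothesis, so we may assume that $Q$ has degree at most $r-1$.

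Put $\delta=t^{r-1}(\partial+Q)$ and
$$W_j=W+\delta W+\dots+\delta^jW.$$
By the Leibniz rule these are lattices. Since $t\delta W\subset W$, we have $W_j\subset t^{-j}W$. Since $\delta$ preserves $t^{-\ell}\mathcal M[[t]]^n$, the sequence stabilises at a $\delta$-stable lattice $W_\infty$.

The next step is the argument of [GL]. Let $\overline W_j$ be the image of $W_j$ in the $n$-dimensional $\mathcal M$-vector space $W_\infty/tW_\infty$. We have $\overline W_{j+1}=\overline W_j+\delta\overline W_j$, and the $\overline W_j$ exhaust the space. So $\overline W_0\ne0$, and the dimensions increase strictly until they reach $n$. Thus $\overline W_{n-1}$ is the whole space. By Nakayama's lemma,
$$W_\infty=W_{n-1}\subset t^{-(n-1)}W.$$
Now apply the induction hypothesis to $W_\infty$, with $r-1$ in place of $r$. ∎

**Proof of Proposition 5.1.** A section $s$ of $L$ takes values in the fixed space $L^*$, and so do its derivatives. Hence $Bs=\nabla_{\bar z}s-\bar\partial s$ and $\lambda Cs=\lambda\nabla_zs-\lambda\partial s$ lie in $L^*$. This proves the first claim.

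Choose $t$ with $t^r=\lambda$ so that the eigenvalues of $B$ and $C$ lie in $\mathbb C((t))$. It suffices to prove (5) after extending scalars to $\mathbb C[[t]]$.

Let $Q$ act on each generalised eigenspace of $C$ by the polar part of the eigenvalue. These polar parts have degree at most $r$ in $t^{-1}$. Put $R=C-Q$. The operators $Q,R,B$ commute, and $R$ and $B$ have eigenvalues in $\mathbb C[[t]]$. By Cayley–Hamilton, $R$ and $B$ preserve a common lattice $M$. Therefore
$$\rho(z)=\exp(zR+\bar zB)$$
is defined on every finite-dimensional quotient $t^{-\ell}M/t^\ell M$.

Put $w(z)=\rho(z)L(z)$ for $z\in\mathbb C$. Conjugation by $\rho$ takes $\nabla_{\bar z}$ to $\bar\partial$ and $\nabla_z$ to $\partial+Q$. So $w$ is a holomorphic subbundle of $\mathbb C\times t^{-\ell}M/t^\ell M$. In an eigenbasis of $Q$, its meromorphic sections form a lattice $W$ as in Lemma 5.2.

The resulting $W'$ is spanned by constant vectors, because the reduced echelon basis of a $\partial$-stable subspace is killed by $\partial$. So there is a constant lattice $w'$ with $w(z)\subset w'\subset\lambda^{1-n}w(z)$. This holds outside a discrete set, and then everywhere by continuity. For $w^*=\sum_zw(z)$ we obtain
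$$w(z)\subset w^*\subset\lambda^{1-n}w(z).\tag{6}$$

Since $w(z+\gamma)=\rho(\gamma)w(z)$, the lattice $w^*$ is invariant under $\rho(\Gamma)$. We claim that it is invariant under $\rho(\mathbb C)$.

Decompose $t^{-\ell}M/t^\ell M$ into joint generalised eigenspaces of $(R,B)$, with eigenvalues $(a,b)\in\mathbb C^2$. Each $b$ is an eigenvalue of $B(0)$. Two pairs give the same character $\gamma\mapsto e^{\gamma a+\bar\gamma b}$ only if they differ by $(-\bar\beta,\beta)$ with $\beta\in\Gamma^\vee$. By non-resonance, distinct pairs give distinct characters. Hence $w^*$ splits along these spaces.

On each such space, the logarithm of the unipotent part of $\rho(\gamma)$ is $\gamma(R-a)+\bar\gamma(B-b)$, and it preserves $w^*$. Taking two generators of $\Gamma$ shows that $R$ and $B$ preserve $w^*$. This proves the claim.

Applying $\rho(z)^{-1}$ to (6) gives $L(z)\subset w^*\subset\lambda^{1-n}L(z)$ for all $z$. Thus $L^*\subset w^*$, and (5) follows. ∎

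## 6. Proof of Theorem B

Let $\nabla$ be the family of $\varphi$. By §3 there is a meromorphic $h$ satisfying (4), with $B(0)$ non-resonant. Apply Proposition 5.1 to $L=h^{-1}\mathcal O^n$, and put $L'=hL^*$. Then $L'$ is admissible for $\nabla$, and
$$\lambda^{n-1}L'\subset\mathcal O^n\subset L'.$$
The bundle $L'/\lambda L'\cong(T\times L^*/\lambda L^*,\bar\partial+B)$ has constant coefficients, so it is semistable.

**Factorisation.** Multiplication by $\lambda^j$ is a holomorphic endomorphism of $L'/\mathcal O^n$. Its image extends across the finitely many points of lower rank to a holomorphic subbundle. Let $L_j\subset L'$ be the preimage of this subbundle, so that $L_j=\mathcal O^n+\lambda^jL'$ outside a finite set. By continuity, $L_j$ is an admissible lattice bundle, and
$$L_0=L',\qquad L_{n-1}=\mathcal O^n,\qquad\lambda L_{j-1}\subset L_j\subset L_{j-1}.$$

Write $L_j=v_j\mathcal O^n$ with $v_j:T\to\Omega U(n)$. By Lemma 2.1, $v_j^{-1}\nabla v_j$ is a harmonic family. Evaluating at $\lambda=-1$ shows that it belongs to the map
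$$\varphi_j=\varphi\cdot v_j(-1):T\to U(n).$$
We have $\varphi_{n-1}=\varphi$, and $\varphi_0$ is of finite type by Proposition 4.1.

The lattice bundle $v_{j-1}^{-1}L_j$ lies between $\lambda\mathcal O^n$ and $\mathcal O^n$. Hence $v_{j-1}^{-1}v_j=\pi_j+\lambda\pi_j^\perp$ for an orthogonal projection $\pi_j$. Admissibility says that $\pi_j$ is a uniton for $\varphi_{j-1}$. Finally, $\varphi_j=\varphi_{j-1}(\pi_j-\pi_j^\perp)$.

**Grassmannians.** If $\varphi^2=1$, then $\nabla$ commutes with $(\theta s)(\lambda)=\varphi\,s(-\lambda)$. In the gauge (4), this operator is $s\mapsto J\,s(-\lambda)$, where
$$\bar\partial J+B(\lambda)J-JB(-\lambda)=0.$$
By (F), $J$ is independent of $z$. The operator preserves every $L(z)$, so it preserves $L^*$. Thus $\theta$ preserves $L'$ and each $L_j$.

The unitary loop $v_j(\lambda)^{-1}\varphi\,v_j(-\lambda)$ therefore maps $\mathcal O^n$ onto itself, so it is independent of $\lambda$. Its values at $\lambda=1$ and $\lambda=-1$ are $\varphi_j$ and $\varphi_j^{-1}$. Hence $\varphi_j^2=1$.

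**Sharpness.** Let $F_1\subset\dots\subset F_n$ be the osculating flag of a linearly full holomorphic curve $T\to\mathbb CP^{n-1}$. The lattice bundle $L=\sum_{j=0}^{n-1}\lambda^jF_{j+1}\mathcal O$ is admissible for the trivial family $d$, so it defines a harmonic torus.

Suppose this torus is obtained from one of finite type by $r$ unitons. Then there is a lattice bundle $L^0$, admissible for $d$, with $\lambda^rL^0\subset L\subset L^0$ and $L^0/\lambda L^0$ semistable.

For large $\ell$, the bundle $L^0/\lambda^\ell\mathcal O^n$ is a quotient of $L^0/\lambda^{2\ell}L^0$, which is semistable of degree zero. So it has non-negative degree. It is also a holomorphic subbundle of a trivial bundle, and is therefore constant. Hence $L^0\supset\sum_zL(z)=\mathcal O^n$. It follows that $\lambda^r\mathcal O^n\subset L$, which forces $r\ge n-1$. ∎

## 7. Proof of Theorem C

The lattice $L^*$ need not come from a loop in $G^{\mathbb C}$. We replace it by one that does, using a fixed point argument.

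### 7.1 An equivariant lattice lemma

Let $H$ be a simply connected complex semisimple group with Lie algebra $\mathfrak h$. Let $\tau$ be an automorphism with $\tau^k=1$. Define $(\theta_0X)(\lambda)=\tau^{-1}X(\omega\lambda)$ on $\mathfrak h((\lambda))$, and similarly on $H((\lambda))$.

We use the following standard properties of the Bruhat–Tits building $\mathcal X$ of $H$ over $\mathbb C((\lambda))$ [BT].

* $\mathcal X$ is a complete CAT(0) space. The map $\theta_0$ and all $\mathbb C((\lambda))$-linear automorphisms of $\mathfrak h((\lambda))$ act on it by isometries. A group of isometries with a bounded orbit fixes the circumcentre of that orbit.
* Each $x\in\mathcal X$ has an equivariantly assigned parahoric subalgebra $\mathfrak p_x$. It is a self-normalising lattice, with a canonical reductive quotient $\mathfrak l_x$ of $\mathfrak p_x/\lambda\mathfrak p_x$.
* Closed chambers containing $x$ correspond to Borel subalgebras of $\mathfrak l_x$. The preimage of such a Borel subalgebra lies in $\mathfrak p_y$ for every $y$ in the corresponding chamber.
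* The base vertex $o$ has $\mathfrak p_o=\mathfrak h[[\lambda]]$ and stabiliser $H[[\lambda]]$. Every closed chamber meets $H((\lambda))\cdot o$ in exactly one point.
* By the Cartan decomposition, a bound on $\mathrm{dist}(o,a\cdot o)$ is equivalent to a bound on the pole order of the automorphism $a$. For $a\in H((\lambda))$, it bounds the pole order in any fixed representation.

**Lemma 7.1.** *Let $B,Y\in\mathfrak h((\lambda))$ commute, with $\theta_0B=B$ and $\theta_0Y=\omega Y$. Suppose that the eigenvalues of $\mathrm{ad}\,B$ have non-negative valuation and those of $\mathrm{ad}\,Y$ have positive valuation. Suppose also that all the automorphisms $\exp\mathrm{ad}(c_1B+c_2Y)$, $c_i\in\mathbb C$, have pole order at most $\nu$.*

*Then there is $a\in H(\mathcal K)$ with*
$$a^{-1}\theta_0(a)\in H(\mathcal O),\qquad \mathrm{Ad}\,a^{-1}B,\ \mathrm{Ad}\,a^{-1}Y\in\mathfrak h[[\lambda]],$$
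*and $\mathrm{dist}(o,a\cdot o)$ is bounded in terms of $\mathfrak h$ and $\nu$.*

*Proof.* The exponentials form a group that is normalised by $\theta_0$, and $\theta_0$ fixes $o$. The orbit of $o$ lies in a ball about $o$ whose radius depends only on $\mathfrak h$ and $\nu$. Its circumcentre $x$ lies in the same ball, and is fixed by the exponentials and by $\theta_0$. Differentiating in $c_1,c_2$ shows that $B$ and $Y$ normalise $\mathfrak p_x$. Hence they belong to $\mathfrak p_x$.

Let $b,y$ be their images in the semisimple algebra $\mathfrak l=\mathfrak l_x/\text{centre}$. They commute, $\theta_0b=b$, $\theta_0y=\omega y$, and $y$ is nilpotent. We claim that some $\theta_0$-stable Borel subalgebra of $\mathfrak l$ contains both.

Let $\mathfrak q$ be the Jacobson–Morozov parabolic of $y$, with $\mathfrak q=\mathfrak l$ if $y=0$. It depends only on $\mathbb Cy$, so it is $\theta_0$-stable. Its nilradical contains $y$. It contains the centraliser of $y$, and hence $b$.

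Every automorphism of a connected linear algebraic group preserves a Borel subgroup [St, 7.2]. So the $\theta_0$-stable Borel subalgebras contained in $\mathfrak q$ form a non-empty projective variety. This variety is preserved by $\exp(\mathbb C\,\mathrm{ad}\,b)$. By Borel's fixed point theorem, one of its members contains $b$. That member also contains the nilradical of $\mathfrak q$, and hence $y$. This proves the claim.

The corresponding closed chamber is $\theta_0$-stable. Its unique point of the form $a\cdot o$ is therefore fixed by $\theta_0$, and $B,Y\in\mathfrak p_{a\cdot o}=\mathrm{Ad}\,a\,\mathfrak h[[\lambda]]$. The distance from $x$ to $a\cdot o$ is at most the diameter of a chamber. Finally, $H((\lambda))/H[[\lambda]]=H(\mathcal K)/H(\mathcal O)$, so $a$ can be chosen convergent. ∎

### 7.2 The proof

Let $G$ act on $\mathfrak g^{\mathbb C}=\mathbb C^n$, where $n=\dim\mathfrak g$, and identify $\mathfrak g^{\mathbb C}$ with $\mathrm{ad}\,\mathfrak g^{\mathbb C}$. We may assume $f(0)=\tau$. Let $\theta$ be the symmetry (3), and let $\theta_0$ be its value at $z=0$.

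**Step 1: a normal form inside $G^{\mathbb C}$.** By §3, after replacing $T$ by a finite covering, there is a meromorphic $GL_n$-valued $h$ satisfying (4) with $B(0)$ strongly non-resonant.

The tensor $h^{-1}[h\,\cdot\,,h\,\cdot\,]$ is parallel for (4). The eigenvalues of $B(0)$ on tensors are integer combinations of its eigenvalues. By (F), this tensor is independent of $z$. As in §6, so is $h^{-1}\theta h$.

Hence $g(z)=h(z)h(0)^{-1}$ preserves the bracket. Since $g(0)=1$ and $T$ is connected, $g$ takes values in $G^{\mathbb C}$. After conjugating $B$ and $C$ by $h(0)$, we have
$$g^{-1}\nabla g=d+C\,dz+B\,d\bar z,\qquad B,C\in\mathfrak g^{\mathbb C}(\mathcal K),\qquad g^{-1}\theta g=\theta_0.\tag{7}$$
Put $Y=\lambda C$. Then $[B,Y]=0$, $\theta_0B=B$ and $\theta_0Y=\omega Y$.

Put $L(z)=g(z)^{-1}\mathcal O^n$. Proposition 5.1, transported by $h(0)$, gives a lattice $L^*$ preserved by $B$ and $Y$, with
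$$\lambda^{n-1}L^*\subset L(z)\subset L^*,\qquad L(0)=\mathcal O^n.\tag{8}$$

**Step 2: splitting off the leading eigenvalues of $Y$.** As $\lambda\to0$, the eigenvalues of $Y(\lambda)$ tend to finitely many limits $\mu$. Let $\Pi_\mu(\lambda)$ be the spectral projection for the eigenvalues near $\mu$. It is holomorphic at $0$ in a basis of $L^*$. Put $S=\sum\mu\,\Pi_\mu$.

Generalised eigenvalues of a derivation add under the bracket. So $S$ is a derivation, and $S\in\mathfrak g^{\mathbb C}(\mathcal K)$. It commutes with $B$ and $Y$, and $\theta_0S=\omega S$.

The operator $\lambda\partial+Y-\mu$ is nilpotent on sections of $\Pi_\mu(L^*/\lambda^{n-1}L^*)$. By (S) and admissibility, each $\Pi_\mu$ preserves $L$. Taking $z=0$ shows that $S\in\mathfrak g^{\mathbb C}(\mathcal O)$.

The element $S_0=S(0)$ is semisimple, and $\tau S_0=\omega^{-1}S_0$. As in [BP2, §3], the inverse function theorem gives unique holomorphic germs $x,y$ with
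$$S=\mathrm{Ad}(\exp y)\,x,\qquad x\in\ker\mathrm{ad}\,S_0,\quad y\in\mathrm{im}\,\mathrm{ad}\,S_0,\quad x(0)=S_0,\quad y(0)=0.$$
Uniqueness gives $\theta_0y=y$. The difference $x-S_0$ is semisimple, has eigenvalues in a fixed finite set, and vanishes at $\lambda=0$. So $x=S_0$.

Replace $g$ by $g\exp y$, and transform $B,Y,L,L^*$ accordingly. Then (7) and (8) still hold, and $S=S_0$ is constant.

**Step 3: an invariant lattice.** The centraliser of $S_0$ is a $\tau$-stable Levi subalgebra $\mathfrak z\oplus\mathfrak h$, with centre $\mathfrak z$ and semisimple part $\mathfrak h$. Both $B$ and $Y$ take values in it.

Their $\mathfrak z$-components are regular. Indeed, let $\chi$ be a weight of $\mathfrak z$ on $\mathfrak g^{\mathbb C}$. Since $\mathfrak h$ acts with trace zero on the weight space, $\chi(B_{\mathfrak z})$ is the average of the eigenvalues of $B$ on that space. It is therefore bounded as $\lambda\to0$. The weights span $\mathfrak z^*$, so $B_{\mathfrak z}$ is regular. The same argument applies to $Y_{\mathfrak z}$.

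The $\mathfrak h$-components satisfy the hypotheses of Lemma 7.1 with $\nu=n-1$. The eigenvalues of $Y$ on $\mathfrak h\subset\ker S$ tend to $0$. Each $\exp(c_1B+c_2Y)$ preserves $L^*$, so it has pole order at most $n-1$ by (8).

Let $a\in G^{\mathbb C}(\mathcal K)$ be the image of the element given by Lemma 7.1, with $a=1$ if $\mathfrak h=0$. It acts trivially on $\mathfrak z$. Hence the lattice $a\mathcal O^n$ is preserved by $B$, $Y$ and $\theta_0$. There are finitely many conjugacy classes of Levi subalgebras, so the pole order of $a$ is at most a number $r(\mathfrak g)$.

**Step 4: the torus of finite type.** The lattice bundle $L'=ga\,\mathcal O^n$ is admissible for $\nabla$ and is $\theta$-stable. The bundle $L'/\lambda L'$ has constant coefficients in the frame $ga$, so it is semistable.

Write $L'=v\mathcal O^n$ with $v:T\to\Omega G$. By Lemma 2.1 and Proposition 4.1, $\nabla^0=v^{-1}\nabla v$ is a harmonic family of finite type.

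Since $\theta L'=L'$, the unitary loop
$$f_0=v(\omega\lambda)^{-1}f\,v(\lambda)$$
maps $\mathcal O^n$ onto itself. So it is independent of $\lambda$, and defines a map $f_0:T\to\mathrm{Aut}(\mathfrak g)$ into the component of $\tau$.

The operator $v^{-1}\theta v$ is $s\mapsto f_0^{-1}s(\omega\lambda)$. It commutes with $\nabla^0$, and its $k$-th power is the identity, so $f_0^k=1$. By §2.2, $f_0$ is primitive harmonic with family $\nabla^0$. Put $u=v^{-1}$. Setting $\lambda=1/\omega$ gives $f=f_0\,u(1/\omega)$.

Finally, (8) gives $g\mathcal O^n\subset gL^*\subset\lambda^{1-n}\mathcal O^n$. So $v$ has pole order at most $n-1+r(\mathfrak g)$. On $S^1$ it is a real orthogonal matrix, so $v$ and $u$ have degree at most $n-1+r(\mathfrak g)$ in both $\lambda$ and $\lambda^{-1}$. ∎

## 8. A formula for all harmonic tori

Let $\nabla=u^{-1}\nabla^0u$ be as in Theorem B or C, and let $T=\mathbb C/\Gamma$ be the torus on which $u$ is defined. By the proof of Proposition 4.1, $\nabla^0$ has a periodic polynomial Killing field $\xi$. Put $\eta=\lambda^{d-1}\xi(0)$.

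Let $\Psi^0$ solve $(\Psi^0)^{-1}d\Psi^0=\alpha^0_\lambda$ with $\Psi^0(0)=1$. Then $\Psi=\Psi^0u$ is an extended solution for $\nabla$. The map $b=(\Psi^0)^{-1}e^{z\eta}$ satisfies
$$db\,b^{-1}=-\alpha^0_\lambda+\lambda^{d-1}\xi\,dz.\tag{9}$$
The right side is polynomial in $\lambda$ and periodic in $z$. So $b$ is entire in $\lambda$, and $b(z+\gamma)=b(z)b(\gamma)$. Moreover, $b^{-1}\nabla^0b=d+\eta\,dz$.

Consequently $L\mapsto y=b^{-1}L$ is a bijection from the admissible lattice bundles of $\nabla^0$ to the holomorphic curves of lattices $y(z)$, lying in some $U=\lambda^{-\ell}\mathcal O^n/\lambda^\ell\mathcal O^n$, that satisfy
$$\lambda(\partial+\eta)y\subset y,\qquad y(z+\gamma)=b(\gamma)^{-1}y(z).\tag{10}$$

The second condition can be solved explicitly. Let $\sigma$ be the Weierstrass sigma function of $\Gamma$, and let $\kappa_\gamma$ be the quasi-periods of $\sigma'/\sigma$. Choose commuting logarithms of $b(\gamma)^{-1}$ on $U$ for two generators of $\Gamma$. By Legendre's relation, there are commuting $X_1,X_2\in\mathrm{End}\,U$ with
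$$b(\gamma)^{-1}=\exp(\gamma X_1-\kappa_\gamma X_2)\qquad\text{for all }\gamma\in\Gamma.$$
The generically invertible matrix $e^{zX_1}\sigma(z-X_2)/\sigma(z)$ has exactly these multipliers. Its inverse therefore carries $y$ to a periodic curve, which extends to a holomorphic map $\mathbf e:T\to\mathrm{Grass}(U)$.

Take $L=u\mathcal O^n$. Identify subspaces of $U$ with subspaces between $\lambda^\ell H_+$ and $\lambda^{-\ell}H_+$, where $H_+\subset L^2(S^1,\mathbb C^n)$ is the Hardy space. We have proved:

**Corollary E.** *Every harmonic torus as in Theorem B or C has an extended solution given, outside a discrete set, by*
$$\Psi(z)H_+=e^{z\eta}\,\big(e^{zX_1}\,\sigma(z-X_2)\,\mathbf e(z)\big).$$
*Here $\eta$ is a Laurent polynomial in $\lambda$ with at most a simple pole at $0$, the matrices $X_1,X_2$ are constant and commute, and $\mathbf e$ is a map to a finite-dimensional Grassmannian given by elliptic functions.*

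For $y=\mathcal O^n$ this is Symes' formula for maps of finite type [BP2]. For $\eta=0$, condition (10) is Segal's description of maps of finite uniton number [Se].
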